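\documentclass[letterpaper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{xcolor,mdframed,enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbf{E}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\KL}{\mathrm{KL}}

\title{Query Efficient Stochastic Packing:\\ Correlated Failures and Linear Matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

In a \emph{stochastic packing} problem, each element of a known weighted set system is realized with probability at least $p$. The task is to choose a sparse set $Q$ in advance so that the realized elements of $Q$ contain a nearly optimal feasible solution. For matchings with independent edges and $O(1/p)$ queries per vertex, Derakhshan and Saneian [ICALP'25] obtained a $0.68$-approximation. Behnezhad [2026] recently obtained $1-\eps$ for unweighted graphs. The known ratios are much lower when failures are correlated or the constraints are richer. They are about $1/2$ for weighted matching when vertices can also fail, and about $1/k$ for the intersection of $k$ matroids.

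We prove one theorem that gives a $(1-\eps)$-approximation, with the optimal $O(1/p)$ sparsity and arbitrary weights, for a large class of such problems. Each element may carry $k$ vectors that must be linearly independent across the solution. Its realization may depend on $k$ random variables, which it can share with any number of competing elements. The class contains matching with vertex and edge failures, kidney exchange in which overlapping cycles fail together, the intersection of $k$ matroids represented over a common field, and linear matroid $k$-parity. For matroid parity we also show that the statement is false without linearity.

The proof uses no fractional relaxation. We cut an optimal solution into small random blocks and use Lov\'asz's two-families theorem for subspaces to exchange each block for one that has been queried.

\section{Introduction}

In the \emph{stochastic matching} problem we know a weighted graph whose edges exist independently, each with probability at least $p$. Learning whether an edge exists takes a costly query, and all queries must be chosen at once. We want a subgraph $Q$ of small degree whose realized edges contain, in expectation, almost as heavy a matching as the whole realized graph. Degree $\Omega(1/p)$ is needed for any constant ratio~\cite{AKL16}. With degree $O(1/p)$, Derakhshan and Saneian~\cite{DS25} achieve ratio $0.681$, and Behnezhad~\cite{Beh26} achieves $1-\eps$ in unweighted graphs.

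The problem was introduced by Blum et al.~\cite{Blum15} to model kidney exchange, and it leaves out two features of that application. First, exchanges run along short cycles, so the feasible solutions are not matchings. Second, failures are correlated. If a patient withdraws or a compatibility test fails, every exchange that involves that patient or test disappears. Both features are obstacles for the analyses cited above, which round a fractional solution on independently realized edges. Richer constraints have integrality gaps, and under unrestricted correlation no bounded-degree subgraph beats $2/3$, even for matchings~\cite{AKL16,BDH20}. This leads to a general question, raised for independent elements by Dughmi, Kalayci, and Patel~\cite{DKP23}: \emph{which stochastic packing problems can be solved almost optimally with $O(1/p)$ queries per unit of capacity?}

We show that two local conditions are enough. Given independent random variables $X_1,X_2,\dots$ with finite ranges, a \emph{literal} is a statement ``$X_i=c$'' of positive probability.

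\begin{definition}[$k$-local instance]\label{def:instance}
A $k$-local instance has a finite set $E$ of elements. Each $e\in E$ has
\begin{itemize}[itemsep=0pt,topsep=2pt]
\item a weight $w_e>0$,
\item a set $\Gamma(e)$ of at most $k$ literals on distinct variables, and
\item a list of at most $k$ vectors from a common vector space over an arbitrary field.
\end{itemize}
The element $e$ is \emph{realized} if all literals of $\Gamma(e)$ hold, and $p_e$ is the probability of this event. A set of elements is \emph{feasible} if no two of them mention the same variable and all their vectors together are linearly independent.
\end{definition}

A variable may affect any number of elements, as long as these elements compete with one another. For $Q\subseteq E$, let $\opt(Q)$ be a maximum-weight feasible set of realized elements of $Q$, with ties broken by a fixed rule. Let $\val(Q)$ be its expected weight.

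\begin{mdframed}[backgroundcolor=gray!20]
\begin{theorem}\label{thm:main}
For every $k\ge1$ and $\eps\in(0,1)$ there is $\tau=\tau(k,\eps)>0$ such that every $k$-local instance has a set $Q\subseteq E$ with
\[
\val(Q)\ge(1-\eps)\val(E)
\qquad\text{and}\qquad
\Pr[e\in\opt(Q)]\ge\tau p_e\quad\text{for all }e\in Q.
\]
\end{theorem}
\end{mdframed}

The second property says that each queried element, once realized, is used with constant probability. This forces $Q$ to be sparse with respect to every constraint at once.

\begin{corollary}\label{cor:main}
In each of the following settings, with arbitrary weights, a $(1-\eps)$-approximation is possible without adaptivity.
\begin{enumerate}[label=(\alph*),itemsep=1pt]
\item \textbf{Vertex failures.} Vertices and edges of a graph survive independently, with probabilities at least $p_V$ and $p_E$. An edge is usable if it and both its endpoints survive. For matching, $O_\eps(1/(p_Vp_E))$ queries per vertex suffice.
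\item \textbf{Kidney exchange.} Vertices and arcs of a digraph survive in the same way, and we pack vertex-disjoint surviving cycles of length at most $h$. Then $O_{h,\eps}(1/(p_V^{h-1}p_E^{h}))$ arc queries per vertex suffice.
\item \textbf{Linear matroids.} Elements are realized independently with probability at least $p$. The constraint is linear matroid $k$-parity, or the intersection of $k$ matroids represented over one field. Then one can have $|Q\cap F|\le O_{k,\eps}(1/p)\cdot\rho(F)$ for every $F\subseteq E$, where $\rho(F)$ is the size of the largest feasible subset of $F$.
\item \textbf{Short bids.} Bidders have independent valuations drawn from known finite distributions, and each can receive at most $k$ items. For welfare maximization, it suffices that each bidder, seeing only her own valuation, bids on $O_{k,\eps}(1)$ bundles.
\end{enumerate}
The dependence on the probabilities in (a)--(c) is optimal.
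\end{corollary}

With $p_V=1$, part (a) raises the ratio of~\cite{DS25} from $0.681$ to $1-\eps$. The main content of the theorem lies beyond that case. Parts (a) and (b) show that correlation among competing elements costs nothing in the ratio. Parts (b) and (c) show that an integrality gap costs nothing either. The linear structure, on the other hand, is really needed.

\begin{proposition}\label{prop:lower}
For every $s\ge2$ and $p\in(0,1)$ there is an unweighted matroid parity instance, with independent elements and feasible sets of size at most $s$, in which $\val(Q)\ge(1-\frac1{4s})\val(E)$ requires $|Q|\ge\frac s2\,p^{-s}$.
\end{proposition}

Theorem~\ref{thm:main} concerns the number of queries. We give no polynomial-time procedure for finding $Q$. The constant is also large: $1/\tau$ is exponential in $\mathrm{poly}(k/\eps)$ for unit weights, and doubly exponential in general. For unweighted matching with independent edges, \cite{Beh26} is better in both respects. We leave open the intersection of three or more non-linear matroids.

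\paragraph{Further Related Work.} Table~\ref{table:prior} lists the closest earlier results. Ahmadian, Cohen, and Roghani~\cite{ACR26} obtain near-optimal local sparsifiers for matching under independent vertex arrivals, which corresponds to $k=1$ in part (d).

\begin{table}[htbp]
\centering\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|l|l|l|}
\hline
\textbf{Problem} & \textbf{Reference} & \textbf{Approx.} & \textbf{Degree of $Q$}\\ \hline
Unweighted matching & \cite{ABGR25} & $1-\eps$ & $\mathrm{poly}(1/p)$\\
 & \cite{Beh26} & $1-\eps$ & $O(1/p)$\\ \hline
Weighted matching & \cite{BD20} & $1-\eps$ & super-polynomial in $1/p$\\
 & \cite{DS25} & $0.681$ & $O(1/p)$\\ \hline
Vertex failures, unweighted & \cite{FGH22} & $2/3-\eps$ & independent of $|V|$\\
Vertex failures, weighted & \cite{FGH22} & just above $1/2$ & independent of $|V|$\\ \hline
Unweighted $k$-set packing & \cite{Blum15} & $\Theta(1/k^2)$ & independent of $|V|$\\ \hline
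Intersection of $k$ matroids & \cite{DKP23} & $(1-\eps)/(k+\frac1{k+1})$ & $O(1/p)$\\ \hline
\textbf{All $k$-local instances} & \textbf{This work} & $\boldsymbol{1-\eps}$ & $\boldsymbol{O(1/p)}$\\ \hline
\end{tabular}
\caption{Non-adaptive guarantees, with $k$ and $\eps$ treated as constants. The bound of~\cite{DKP23} also holds for non-linear matroids.}
\label{table:prior}
\end{table}

\section{Technical Overview}

Let the \emph{cost} of $Q$ be its expected realized weight. We select the set that maximizes $\val(Q)-\tau\cost(Q)$. The second property in Theorem~\ref{thm:main} is then immediate, and the work is to show that some set of cost $O(\val(E))$ is nearly optimal. We get there gradually. If the ground set has cost $N\cdot\val(E)$, we reduce the cost to about $N^{3/4}\val(E)$ and lose an $O((\ln N)^{-1/3})$ fraction of the value. Over all rounds, these losses form a geometric series.

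\paragraph{Crucial and Non-crucial Elements.} As in~\cite{BFHR19,DS25}, we query every element that the solution uses often, and a random sample of the others. Earlier analyses then build a fractional matching on the sample. We instead keep an integral solution at all times. We cut it into $L=\mathrm{polylog}\,N$ random blocks of $m$ elements and replace one block at a time.

\paragraph{Blocks Are Interchangeable.} Remove a block $P$ from a random feasible solution, leaving a set $A$, and draw an independent copy $P'$ of $P$. Lov\'asz's two-families theorem~\cite{Lov77} implies that $A\cup P'$ is typically feasible with probability at least $L^{-O(km)}$. So compatibility with the rest of the solution costs only $O(k\ln\ln N)$ bits per element. The same theorem underlies representative families in parameterized algorithms~\cite{Marx09}.

\paragraph{Blocks Are Unpredictable.} A non-crucial element has $\Omega(\ln N)$ bits of entropy to spare, which is far more than compatibility costs. But these surpluses add up over a block only if its elements are nearly independent. We arrange this by conditioning on a few elements of the solution, as in the pinning arguments of~\cite{Mon08,RT12}. Conditioning biases the realization, and we remove the bias with Marton's coupling~\cite{Mar96}. We call the result a \emph{template}.

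\paragraph{Shared Failures.} The new block must also be realized and sampled, and its possible elements share variables. We treat ``$e$ was sampled'' as one more literal. We then split the literals of a block into a \emph{kernel} and a well-spread remainder, following~\cite{ALWZ21,KZ24}. The new block inherits the kernel of the old one, whose ordinary literals are known to hold. It obtains almost all its other literals when a small fraction of the variables is redrawn, by the minimal-fragment argument of Park and Pham~\cite{PP24}. An entropy comparison shows that kernels contain few sampling literals. All terms involving the realization probabilities cancel in this comparison, and this is why the final dependence on $p$ is optimal.

\section{Preliminaries}

\subsection{Notation}

For a set $U$ of literals, $p(U)$ is the product of their probabilities, so $p_e=p(\Gamma(e))$. We write
\[
\cost(Q)=\sum_{e\in Q}p_ew_e,
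\qquad
\Phi(\tau)=\max_{Q\subseteq E}\big(\val(Q)-\tau\cost(Q)\big).
\]
Note that $\Phi(\tau)\ge0$, and that $\Phi(\tau)\to\val(E)$ as $\tau\to0$.

We discard elements that are infeasible on their own. We add a new basis vector for each variable and give it to every element that mentions the variable. We then pad each list to length $2k$ with private new basis vectors. Now each element spans a subspace of dimension $2k$, and a set is feasible exactly when the sum of its subspaces is direct.

The \emph{$n$-fold sum} of an instance consists of $n$ copies, with separate variables and independent vector spaces. It is again $k$-local. Value and cost add over the copies, so its function $\Phi$ is $n$ times that of the original.

Most of the paper deals with integer weights in $\{1,\dots,\Lambda\}$ and a real number $N$ such that $\ell:=\ln N\ge(c_0k\Lambda)^7$, where $c_0$ is a large absolute constant. Table~\ref{table:values} gives the other parameters.

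\begin{table}[htbp]
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|c|c|c|c|}
\hline
\textbf{Variable} & $\delta$ & $L$ & $b$ & $K$ & $\eta$\\ \hline
\textbf{Value} & $\ell^{-1/3}$ & $\lceil\ell^4\rceil$ & $\lceil5\ell\rceil$ & $\exp(\sqrt\ell)$ & $\delta/L$\\ \hline
\end{tabular}
\caption{Parameters of one round.}\label{table:values}
\end{table}

For $c_0$ large enough, they satisfy
\begin{gather}
N\ge2\Lambda,\qquad N^{-1/20}\le\delta\le\frac1{10k\Lambda},\qquad b\le\delta L,\qquad 18k\ell b\le\delta^2L,\label{eq:par1}\\
4\big((k+1)\ln K+k+5\big)\le\delta\ell,\label{eq:par2}\\
(\eta K)^{\delta}\ge2^{k+3}(3L)^{2k}.\label{eq:par3}
\end{gather}
For \eqref{eq:par3}, the logarithm of the left side is at least $\ell^{1/6}/2$, and that of the right side is $O(k\ln\ell)$.

\subsection{Probabilistic and Algebraic Tools}

We write $H$ for entropy and $\KL$ for relative entropy, both with natural logarithms. Gibbs' inequality states that $H(Z)\le\E\ln(1/\pi(Z))$ for every probability distribution $\pi$.

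\begin{proposition}[Lov\'asz~\cite{Lov77}]\label{prop:lovasz}
Let $U_1,\dots,U_t$ be subspaces of dimension $a$ and $V_1,\dots,V_t$ subspaces of dimension $a'$ in a vector space over any field. If $U_i\cap V_j=\{0\}$ holds exactly when $i=j$, then $t\le\binom{a+a'}{a'}$.
\end{proposition}

The next tool is due to Marton~\cite{Mar96}, and the one after it adapts an argument of Park and Pham~\cite{PP24}. We prove both in Section~\ref{sec:deferred}, in the form used here.

\begin{proposition}\label{prop:marton}
Let $\mu$ be a product distribution on a finite space, and let $X'\sim\nu$ with $\KL(\nu\|\mu)<\infty$. From $X'$ and fresh randomness one can generate $X\sim\mu$ so that the probabilities $\alpha_i=\Pr[X_i\ne X_i'\mid X']$ satisfy $\E\sum_i\alpha_i^2\le2\,\KL(\nu\|\mu)$.
\end{proposition}

An \emph{$\eta$-sprinkle} is a random set $Y$ of literals, formed by selecting each variable independently with probability $\eta$ and drawing a fresh value for it. Overwriting the variables with an independent sprinkle does not change their joint distribution.

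\begin{proposition}\label{prop:fragment}
Let $\mathcal G$ be a family of sets, each consisting of at most $g$ literals on distinct variables. Suppose that some random member $G$ of $\mathcal G$ satisfies
\[
\Pr[U\subseteq G]\le\frac{p(U)}{\theta K^{|U|}}\qquad\text{for every set $U$ of literals,}
\]
where $\theta>0$ and $\eta K\ge1$. Let $Y$ be an $\eta$-sprinkle and $t\ge0$. The probability that every member of $\mathcal G$ has more than $t$ literals outside $Y$ is at most $2^g\theta^{-1}(\eta K)^{-t}$.
\end{proposition}

\section{The Algorithm for Selecting $Q$}

\begin{mdframed}
\textbf{Algorithm 1.} Given $\tau>0$, return a set $Q\subseteq E$ that maximizes $\val(Q)-\tau\cost(Q)$.
\end{mdframed}

\begin{claim}\label{claim:marginal}
The output satisfies $\val(Q)\ge\Phi(\tau)$ and $\cost(Q)\le\val(Q)/\tau$. Moreover, $\Pr[e\in\opt(Q)]\ge\tau p_e$ for all $e\in Q$.
\end{claim}
\begin{proof}
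The first two statements follow from $\val(Q)-\tau\cost(Q)=\Phi(\tau)\ge0$. For the third, deleting $e$ from $Q$ lowers the value by at most $w_e\Pr[e\in\opt(Q)]$ and lowers the penalty by $\tau p_ew_e$. By maximality, the first amount is at least the second.
\end{proof}

It remains to show that $\Phi(\tau)$ is close to $\val(E)$ for some constant $\tau$. The following lemma describes one round of cost reduction.

\begin{lemma}\label{lem:step}
Consider a $k$-local instance with weights in $\{1,\dots,\Lambda\}$. If $\cost(E)\le N\val(E)$ and $\ln N\ge(c_0k\Lambda)^7$, then
\[
\Phi(N^{-4/5})\ge\Big(1-\frac{10k\Lambda}{(\ln N)^{1/3}}\Big)\val(E).
\]
\end{lemma}

\subsection{Proof of the Main Theorem}

\begin{lemma}\label{lem:bounded}
If the weights lie in $\{1,\dots,\Lambda\}$ and $\tau=\exp(-(c_0k\Lambda/\eps)^7)$, then $\Phi(\tau)\ge(1-\eps)\val(E)$.
\end{lemma}
\begin{proof}
Put $\tau_j=\tau^{(5/4)^j}$, and let $Q_j$ be the output of Algorithm~1 for $\tau_j$. For $j\ge1$, Claim~\ref{claim:marginal} lets us apply Lemma~\ref{lem:step} to the instance restricted to $Q_j$, with $N=1/\tau_j$. Since $N^{-4/5}=\tau_{j-1}$ and $\val(Q_j)\ge\Phi(\tau_j)$, we get
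\[
\Phi(\tau_{j-1})\ge\Big(1-\frac{10k\Lambda}{(5/4)^{j/3}(\ln(1/\tau))^{1/3}}\Big)\Phi(\tau_j).
\]
We have $\Phi(\tau_j)\to\val(E)$ and $\sum_{j\ge1}(5/4)^{-j/3}\le13$. Chaining the inequalities gives
\[
\Phi(\tau)\ge\big(1-130k\Lambda(\ln(1/\tau))^{-1/3}\big)\val(E)\ge(1-\eps)\val(E).\qedhere
\]
\end{proof}

A standard separation of weight scales removes the restriction on the weights. We defer it to Section~\ref{sec:deferred}.

\begin{claim}\label{claim:weights}
For all $k$ and $\eps$ there is $\tau>0$ such that $\Phi(\tau)\ge(1-\eps)\val(E)$ in every $k$-local instance.
\end{claim}

Theorem~\ref{thm:main} follows by running Algorithm~1 with this $\tau$ and applying Claim~\ref{claim:marginal}. Sections~\ref{sec:reduction}--\ref{sec:tickets} prove Lemma~\ref{lem:step}.

\section{The Reduction}\label{sec:reduction}

We reduce Lemma~\ref{lem:step} to constructing a random solution whose blocks resemble independent samples.

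\begin{definition}[Template]\label{def:template}
Let $m$ be a positive integer and $r=Lm$. A template is a joint distribution of an outcome $X$ of the variables and of \emph{blocks} $P_1,\dots,P_{L'}$, where $L'\le L$ and each block is a sequence of $m$ elements. It must have the following properties.
\begin{enumerate}[label=(\roman*),itemsep=1pt]
\item\label{t:product} $X$ has the original product distribution.
\item\label{t:feasible} The $L'm$ elements are distinct and form a feasible set.
\item\label{t:real} In expectation, at most $\delta r$ of them are not realized by $X$.
\item\label{t:iid} There is a distribution $y$ on $E$ such that the law of each block has relative entropy at most $3m$ with respect to $y^{\otimes m}$.
\end{enumerate}
The \emph{weight} of the template is the expected total weight of its $L'm$ elements.
\end{definition}

\begin{lemma}[The Reduction]\label{lem:reduction}
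Suppose that a $k$-local instance with weights in $\{1,\dots,\Lambda\}$ has a template of weight $W$, with $m$ sufficiently large in terms of $\Lambda$ and $N$. Then
\[
\Phi(N^{-4/5})\ge W-(2k+6)\Lambda\delta r-N^{-21/20}\cost(E).
\]
\end{lemma}

Fix a template. Call $e$ \emph{crucial} if $r\,y(e)\ge p_e/\sqrt N$, and let $C$ be the set of crucial elements. Since $y$ sums to one,
\begin{equation}\label{eq:crucial}
\cost(C)\le\Lambda r\sqrt N.
\end{equation}
For each $e\notin C$ we introduce a new independent variable that equals $1$ with probability $N^{-1/4}$ and $0$ otherwise. The literal stating that it equals $1$ is the \emph{ticket} of $e$. We will query $C$ together with the elements whose tickets hold. Tickets play no part in the definition of a realized element, but sprinkles act on their variables too.

\subsection{Kernels}\label{sec:kernels}

The following construction is done separately for each block $P$ of the template. Mark the elements of $P$ that are realized by $X$, and let $\omega$ be the resulting marked sequence. Let $G(\omega)$ consist of the literals of all marked elements and the tickets of all marked non-crucial elements. This is a set of at most $(k+1)m$ literals on distinct variables. The \emph{type} of $\omega$ is the pair formed by the total weight of $P$ and the number of marks.

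Put $q(U)=p(U)/K^{|U|}$. For each type, we partition the values of $\omega$ of that type with positive probability into \emph{cells}. Let $\Omega$ be the set of those values that are not yet in a cell. While $\Omega$ is nonempty, choose an inclusion-maximal set $S$ of literals such that
\begin{equation}\label{eq:kernel}
\Pr[S\subseteq G(\omega)\mid\omega\in\Omega]\ge q(S).
\end{equation}
Such a set exists because the empty set satisfies \eqref{eq:kernel}. The next cell is the nonempty set $\{\omega\in\Omega:S\subseteq G(\omega)\}$, and $S$ is its \emph{kernel}.

If $U$ is nonempty and disjoint from $S$, then $S\cup U$ violates \eqref{eq:kernel}. Hence every cell $\mathcal C$ with kernel $S$ satisfies
\begin{equation}\label{eq:spread}
\Pr[U\subseteq G(\omega)\setminus S\mid\omega\in\mathcal C]\le q(U)\qquad\text{for every set $U$ of literals.}
\end{equation}
The \emph{kernel of the block} is the kernel of the cell that contains $\omega$. Its literals other than tickets hold in $X$. Its tickets may fail, so we need them to be rare. We prove this in Section~\ref{sec:tickets}.

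\begin{lemma}\label{lem:tickets}
For sufficiently large $m$, the kernel of each block contains at most $\delta m$ tickets in expectation.
\end{lemma}

\subsection{Exchanging a Block}

A block \emph{fits} a set $A$ if it is disjoint from $A$ and their union is feasible. When both are feasible, this holds exactly when their spans intersect trivially.

\begin{claim}\label{claim:fit}
Let $(A,P)$ be a random pair in which $P$ fits $A$, $|P|=m$, and $|A|$ is a fixed number at most $(L-1)m$. For a set $A$, let $\pi(A)$ be the probability that an independent copy of $P$ fits $A$. Then for $0<\theta\le1/2$,
\[
\Pr[\pi(A)<\theta]\le4\theta\,(3L)^{2km}.
\]
\end{claim}
\begin{proof}
Draw $t=\lceil1/\theta\rceil$ independent copies $(A^{(i)},P^{(i)})$ of the pair. Call $i$ \emph{isolated} if no $P^{(j)}$ with $j\ne i$ fits $A^{(i)}$. The spans of the pairs with isolated indices satisfy the hypothesis of Proposition~\ref{prop:lovasz}. So there are always at most $\binom{2kLm}{2km}\le(3L)^{2km}$ isolated indices. On the other hand, their expected number is
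\[
t\,\E\big[(1-\pi(A))^{t-1}\big]\ge\frac1\theta\,(1-\theta)^{1/\theta}\Pr[\pi(A)<\theta]\ge\frac{\Pr[\pi(A)<\theta]}{4\theta}.\qedhere
\]
\end{proof}

We now describe a random experiment that produces a query set, a realization, and a solution. It is used only in the analysis.

\begin{mdframed}
\textbf{Algorithm 2.} Exchanging the blocks of a template.
\begin{enumerate}[itemsep=1pt]
\item Draw $(X,P_1,\dots,P_{L'})$ from the template, and extend $X$ by independent values of the ticket variables. Let $\mathcal C_i$ and $S_i$ be the cell and the kernel of $P_i$.
\item For $i=1,\dots,L'$:
\begin{enumerate}[itemsep=1pt]
\item Let $A_i$ be the union of the current blocks other than the $i$th. Draw an independent $\eta$-sprinkle $Y_i$.
\item Look for a marked sequence $\omega_i'\in\mathcal C_i$ that fits $A_i$ and has $|G(\omega_i')\setminus(S_i\cup Y_i)|\le\delta m$.
\item If there is one, replace the $i$th block by the first such sequence in a fixed order. Otherwise keep $P_i$ and say that round $i$ \emph{fails}.
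\end{enumerate}
\item Obtain $X^*$ by overwriting $X$ with $Y_1,\dots,Y_{L'}$, in this order.
\item Let $Q$ consist of $C$ and all elements whose tickets hold in $X^*$.
\end{enumerate}
\end{mdframed}

The current blocks always form a feasible set of $L'm$ elements. Their total weight never changes, since all members of a cell have the same type.

\begin{claim}\label{claim:fail}
Each round fails with probability at most $5\cdot2^{-m}$.
\end{claim}
\begin{proof}
Condition on the cell $\mathcal C_i$, and put $\theta=2^{-m}(3L)^{-2km}$. Claim~\ref{claim:fit} applies to the conditional distribution of $(A_i,P_i)$. So, except with probability $4\cdot2^{-m}$, the members of $\mathcal C_i$ that fit $A_i$ carry at least a $\theta$ fraction of the probability of the cell.

Fix such an $A_i$, and let $\mathcal G$ be the family of the sets $G(\omega)\setminus S_i$ over these members $\omega$. Draw $\omega$ from the cell, conditioned on fitting $A_i$. By \eqref{eq:spread}, $\Pr[U\subseteq G(\omega)\setminus S_i]\le q(U)/\theta$ for every $U$. The sprinkle $Y_i$ is independent of $(\mathcal C_i,A_i)$. By Proposition~\ref{prop:fragment} and \eqref{eq:par3}, the round now fails with probability at most
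\[
2^{(k+1)m}\cdot2^m(3L)^{2km}\cdot(\eta K)^{-\delta m}\le2^{-m}.\qedhere
\]
\end{proof}

\subsection{Proof of Lemma~\ref{lem:reduction} (The Reduction)}

The sprinkles are independent of $X$ and of one another, so $X^*$ has the product distribution. In particular $Q$, which depends only on the ticket variables of $X^*$, is independent of the original variables of $X^*$. Call an element of the final blocks \emph{lost} if it lies outside $Q$ or is not realized by $X^*$. The remaining elements form a feasible realized subset of $Q$. Therefore
\begin{equation}\label{eq:lost}
\E[\val(Q)]\ge W-\Lambda\cdot\E[\text{number of lost elements}].
\end{equation}

We count all elements of failed rounds as lost. By Claim~\ref{claim:fail}, these number at most $\delta r$ in expectation when $m$ is large. We also count the unmarked elements of each $\omega_i'$ as lost. There are as many of them as there were in $P_i$, so by Property~\ref{t:real} they total at most $\delta r$ in expectation.

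A marked element of $\omega_i'$ is lost only if one of its literals in $G(\omega_i')$ is false in $X^*$. Each literal of $G(\omega_i')$ belongs to one element of $\omega'_i$, and it is of at least one of four kinds.
\begin{enumerate}[itemsep=1pt]
\item It lies outside $S_i\cup Y_i$. There are at most $\delta m$ such literals.
\item It is a ticket in $S_i$. By Lemma~\ref{lem:tickets}, there are at most $\delta m$ of these in expectation.
\item It is another literal of $S_i$. It then holds in $X$, so it can be false only if its variable is overwritten. As $S_i$ is independent of the sprinkles, this has probability at most $\eta L=\delta$. In expectation, at most $k\delta m$ such literals are false.
\item It lies in $Y_i$. It can then be false only if a later sprinkle overwrites it. The later sprinkles are independent of $(\omega_i',Y_i)$, so in expectation at most $(k+1)\delta m$ such literals are false.
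\end{enumerate}
Summing over at most $L$ rounds, the expected number of lost elements is at most $2\delta r+(2k+3)\delta r=(2k+5)\delta r$.

Finally, \eqref{eq:crucial} and \eqref{eq:par1} give
\[
N^{-4/5}\,\E[\cost(Q)]\le N^{-4/5}\big(\Lambda r\sqrt N+N^{-1/4}\cost(E)\big)\le\Lambda\delta r+N^{-21/20}\cost(E).
\]
The lemma follows from \eqref{eq:lost}, because $\Phi(N^{-4/5})\ge\E[\val(Q)-N^{-4/5}\cost(Q)]$. \qed

\section{Constructing a Template}\label{sec:template}

We pass to a sum of many copies, in which the optimal solution has an almost fixed size. In this section the original instance and $N$ are fixed, and $n\to\infty$.

\begin{lemma}[Template Lemma]\label{lem:template}
Assume the hypotheses of Lemma~\ref{lem:step}, and let $v=\val(E)>0$. For all large $n$, the $n$-fold sum has a template with $r\le nv$ and weight at least $nv-\Lambda\delta r-o(n)$. Its block length $m$ tends to infinity with $n$.
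\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
There is nothing to prove if $\val(E)=0$. Otherwise apply Lemma~\ref{lem:reduction} to the template of Lemma~\ref{lem:template}. The $n$-fold sum has cost at most $Nnv$, so
\[
n\,\Phi(N^{-4/5})\ge nv\big(1-(2k+7)\Lambda\delta-N^{-1/20}\big)-o(n)\ge nv(1-10k\Lambda\delta)-o(n).
\]
Divide by $n$ and let $n\to\infty$.
\end{proof}

The rest of this section proves Lemma~\ref{lem:template}.

\paragraph{A random ordering of the optimum.} Let $s=\E|\opt(E)|$ in the original instance, so that $v/\Lambda\le s\le v$. Put $m=\lfloor(ns-n^{2/3})/L\rfloor$ and $r=Lm$. For large $n$, the elements of the sum satisfy
\begin{equation}\label{eq:mass}
\sum_ep_e\le Nnv\le2N\Lambda r\le N^2r.
\end{equation}
Let $M$ be the union of the optimal solutions of the $n$ copies. By Chebyshev's inequality, for large $n$ the event
\[
\big||M|-ns\big|\le n^{2/3}\qquad\text{and}\qquad w(M)\ge nv-n^{2/3}
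\]
has probability at least $1/2$. Let $X'$ be the outcome of the variables conditioned on this event. Given $X'$, let $e_1,\dots,e_r$ be a uniformly random sequence of $r$ distinct elements of $M$. This sequence is exchangeable, and its weight is always at least $nv-o(n)$.

Write $F_j=(e_1,\dots,e_j)$, and let $\mu$ be the original product distribution. For a sequence $f$ of elements, put $p_f=\prod_{e\in f}p_e$. Since $r(r-1)\cdots(r-j+1)\ge(r/3)^j$, we have
\begin{equation}\label{eq:joint}
\Pr[X'=x,\ F_j=f]\le2\,(3/r)^j\mu(x).
\end{equation}
The left side is zero unless $f$ is feasible and realized by $x$. The elements of a feasible set mention disjoint variables, so summing over $x$ gives
\begin{equation}\label{eq:seq}
\Pr[F_j=f]\le2\,(3/r)^jp_f.
\end{equation}

\paragraph{Choosing how many elements to condition on.} For $0\le j<r$, define
\[
D_j=\E\ln(r/p_{e_1})-H(e_{j+1}\mid F_j).
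\]
By exchangeability, $D_j$ is nondecreasing in $j$. Gibbs' inequality, applied with the distribution proportional to $p_e$, and \eqref{eq:mass} give $D_0\ge-2\ell$. The chain rule and \eqref{eq:seq} give
\[
\sum_{j<r}D_j=\E\ln(r^r/p_{F_r})-H(F_r)\le\ln2+r\ln3\le2r.
\]
Hence $(r-j)D_j\le2r+2\ell j$. For $j\le r/2$ this yields $D_j\le4+2\ell$, and so $D_j-D_0\le5\ell$. By \eqref{eq:par1} we have $bm\le r/2$. Since $b\ge5\ell$, there is $j\in\{0,m,\dots,(b-1)m\}$ with $D_{j+m}-D_j\le1$. Fix this $j$.

\paragraph{Choosing the elements to condition on.} For a possible value $f$ of $F_j$, let $y_f$ be the law of $e_{j+1}$ given $F_j=f$. Let $\Delta_1(f)$ be the relative entropy of the law of $(e_{j+1},\dots,e_{j+m})$ given $F_j=f$ with respect to $y_f^{\otimes m}$. Each coordinate has law $y_f$, so
\[
\E\,\Delta_1(F_j)=m\,H(e_{j+1}\mid F_j)-H(e_{j+1},\dots,e_{j+m}\mid F_j)=\sum_{i=0}^{m-1}(D_{j+i}-D_j)\le m.
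\]
Next consider the variables not mentioned by $f$. Let $\nu_f$ be their law in $X'$ given $F_j=f$, let $\mu_f$ be their original product law, and put $\Delta_2(f)=\KL(\nu_f\|\mu_f)$. The event $F_j=f$ fixes the values of all other variables, and these values have probability $p_f$ under $\mu$. So by \eqref{eq:joint}, the density of $\nu_f$ with respect to $\mu_f$ is at most $2(3/r)^jp_f/\Pr[F_j=f]$. Jensen's inequality and \eqref{eq:mass} give
\[
\E\,\Delta_2(F_j)\le\ln\sum_f2\,(3/r)^jp_f\le\ln2+j\ln(3N^2)\le3\ell bm.
\]
By Markov's inequality, some $f$ has both $\Delta_1(f)\le3m$ and $\Delta_2(f)\le9\ell bm$. From now on we condition on $F_j=f$.

\paragraph{The template.} Cut $e_{j+1},\dots,e_r$ into $L'=L-j/m$ consecutive blocks of length $m$. We have dropped $j\le bm\le\delta r$ elements, so the weight is as claimed. Property~\ref{t:feasible} is clear. Property~\ref{t:iid} holds with $y=y_f$, because all blocks have the same law.

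On the variables not mentioned by $f$, generate $X$ from $X'$ by Proposition~\ref{prop:marton}. Draw the remaining variables of $X$ afresh. This gives Property~\ref{t:product}.

For Property~\ref{t:real}, note that the elements of the blocks are realized by $X'$. They mention a set $Z$ of at most $kr$ variables, each variable once, and none of these is mentioned by $f$. By the Cauchy--Schwarz inequality and \eqref{eq:par1}, the expected number of these elements not realized by $X$ is at most
\[
\E\sum_{i\in Z}\alpha_i\le\sqrt{kr}\,\Big(\E\sum_i\alpha_i^2\Big)^{1/2}\le\sqrt{kr\cdot18\ell bm}=r\sqrt{18k\ell b/L}\le\delta r.
\]
This completes the proof of Lemma~\ref{lem:template}. \qed

\section{Proof of Lemma~\ref{lem:tickets}}\label{sec:tickets}

Let $P=(e_1,\dots,e_m)$ be a block of the template, and let $S$ be its kernel. Let $T$ be the set of elements whose tickets lie in $S$. These are marked, non-crucial elements of $P$. We must show that $\E|T|\le\delta m$.

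Any set $G(\omega)$ that contains the ticket of $e$ also contains $\Gamma(e)$. Maximality in \eqref{eq:kernel} therefore gives $\Gamma(e)\subseteq S$ for all $e\in T$. Let $S_0$ be what is left of $S$ after removing the tickets and the literals of the elements of $T$. We bound $H(S)$ from above and from below in terms of
\[
B=\E\Big[\ln\frac1{p(S_0)}+\sum_{e\in T}\ln\frac1{p_e}\Big].
\]

\begin{claim}\label{claim:upper}
For sufficiently large $m$, we have $H(S)\le B+\frac\ell4\,\E|T|+(k+1)m\ln K+m$.
\end{claim}
\begin{proof}
Suppose that the cell $\mathcal C$, with kernel $S_{\mathcal C}$, was taken from the set $\Omega_{\mathcal C}$ of remaining values. By \eqref{eq:kernel}, $\Pr[\mathcal C]\ge q(S_{\mathcal C})\Pr[\Omega_{\mathcal C}]$. The cell determines $S$, so
\[
H(S)\le\E\ln\frac1{q(S)}+\sum_{\mathcal C}\Pr[\mathcal C]\ln\frac1{\Pr[\Omega_{\mathcal C}]}.
\]
Consider a type of total probability $a$. Each of its cells lowers the remaining probability from $\Pr[\Omega_{\mathcal C}]$ to $\Pr[\Omega_{\mathcal C}]-\Pr[\mathcal C]$. So its cells contribute at most $\int_0^a\ln(1/u)\,du=a\ln(1/a)+a$ to the last sum. There are at most $\Lambda m(m+1)$ types. The whole sum is therefore at most $\ln(\Lambda m(m+1))+1$, which is at most $m$ for large $m$.

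Each ticket has probability $N^{-1/4}$, and $|S|\le(k+1)m$. Hence $\E\ln(1/q(S))\le B+\frac\ell4\E|T|+(k+1)m\ln K$.
\end{proof}

\begin{claim}\label{claim:lower}
We have $H(S)\ge B+\frac\ell2\,\E|T|-(k+4)m$.
\end{claim}
\begin{proof}
The set $S$ determines $S_0$ and $T$, so $H(S)\ge H(S_0)+H(T\mid S_0)$. The literals of $S_0$ hold in $X$, which has the product distribution. Thus $\Pr[S_0=U]\le p(U)$ for every $U$, and
\begin{equation}\label{eq:s0}
H(S_0)\ge\E\ln(1/p(S_0)).
\end{equation}

Fix an ordering of each set $\Gamma(e)$. Let $\sigma$ record, for each position $i$, the indices of the literals of $e_i$ that lie in $S$ and whether $e_i\in T$. It takes at most $2^{(k+1)m}$ values. Let $J=\{i:e_i\notin T\}$, which is determined by $\sigma$, and let $P_J=(e_i)_{i\in J}$. The pair $(\sigma,P_J)$ determines $S_0$. Given $\sigma$, $P_J$ and $T$, there are at most $|T|!\le r^{|T|}$ possibilities for $P$. The chain rule now gives
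\[
H(P)\le(k+1)m+H(P_J\mid\sigma)+H(T\mid S_0)+\E|T|\cdot\ln r.
\]
Property~\ref{t:iid} bounds the left side from below. Gibbs' inequality, applied for each value of $\sigma$, bounds the second term from above:
\[
H(P)\ge\E\sum_{i=1}^m\ln\frac1{y(e_i)}-3m,
\qquad
H(P_J\mid\sigma)\le\E\sum_{i\in J}\ln\frac1{y(e_i)}.
\]
The elements of $T$ are non-crucial, so they satisfy $r\,y(e)<p_e/\sqrt N$. Therefore
\[
H(T\mid S_0)\ge\E\sum_{e\in T}\ln\frac1{r\,y(e)}-(k+4)m\ge\E\sum_{e\in T}\Big(\ln\frac1{p_e}+\frac\ell2\Big)-(k+4)m.
\]
Adding \eqref{eq:s0} proves the claim.
\end{proof}

When we compare the two claims, the term $B$ cancels and we obtain
\[
\frac\ell4\,\E|T|\le\big((k+1)\ln K+k+5\big)m.
\]
By \eqref{eq:par2}, this gives $\E|T|\le\delta m$. \qed

\section{Deferred Proofs}\label{sec:deferred}

\begin{proof}[Proof of Proposition~\ref{prop:marton}]
Let $\mu_i$ be the $i$th factor of $\mu$, and let $\nu_i$ be the law of $X_i'$ given $X'_1,\dots,X'_{i-1}$. Put $u_i=\mu_i(X_i')/\nu_i(X_i')$. Given $X'$, independently for each $i$, set $X_i=X_i'$ with probability $\min(1,u_i)$. Otherwise draw $X_i$ from the distribution proportional to $(\mu_i-\nu_i)_+$.

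Given the first $i-1$ coordinates of $X'$ and of $X$, the law of $X_i'$ is still $\nu_i$. The law of $X_i$ is then $\min(\mu_i,\nu_i)+(\mu_i-\nu_i)_+=\mu_i$. Hence $X\sim\mu$.

We have $\alpha_i\le(1-u_i)_+$, and $(1-u)_+^2\le2(u-1-\ln u)$ for all $u>0$. The bound follows because $\E u_i\le1$ and $\sum_i\E\ln(1/u_i)=\KL(\nu\|\mu)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fragment}]
A \emph{fragment} of $Y$ is an inclusion-minimal member of $\{G'\setminus Y:G'\in\mathcal G\}$. Every member of $\mathcal G$ contains a fragment. On the event in question, all fragments have more than $t$ literals. Keeping $Y$ fixed and summing over its fragments $U$, we then get
\[
1\le\sum_U\Pr[U\subseteq G]\le\theta^{-1}(\eta K)^{-t}\sum_U\eta^{|U|}p(U).
\]
By Markov's inequality, it suffices to show that the last sum has expectation at most $2^g$.

For each possible value $z$ of a sprinkle that contains some member of $\mathcal G$, fix one such member $\chi(z)$. Let $U=G'\setminus Y$ be a fragment of $Y$, and let $z$ be $Y$ overwritten by $U$. The literals of $G'$ are on distinct variables, so $G'\subseteq z$ and $\chi(z)$ is defined. Moreover $\chi(z)\setminus Y\subseteq U$, and minimality forces equality. Thus $U\subseteq\chi(z)$, so at most $2^g$ sets $U$ can occur with a given $z$.

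For fixed $z$ and $U$, the sprinkle $Y$ must agree with $z$ outside the variables of $U$. The probability of this agreement, multiplied by $\eta^{|U|}p(U)$, is exactly $\Pr[Y=z]$. Summing over $U$ and $z$ gives at most $2^g$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:weights}]
We separate weight scales as Gupta and Peng do for matchings~\cite{GP13}. We may assume that $\beta=1/\eps$ is an integer at least $2$, and it suffices to prove the claim with $(1-\eps)^5$ in place of $1-\eps$.

Put $R=4k\beta$, and let class $i$ consist of the elements with $R^i\le w_e<R^{i+1}$. For some residue modulo $\beta$, the classes with that residue contribute at most $\eps\val(E)$ to the expected weight of $\opt(E)$. Delete them. The other classes form groups $E_g$, each made of $\beta-1$ consecutive classes, and $\sum_g\val(E_g)\ge(1-\eps)\val(E)$.

In a group whose lowest class is $i$, round the weights down to multiples of $R^i/\beta$. Each weight keeps at least a $1-\eps\ge1/2$ fraction of its value. After scaling, the weights are positive integers at most $\Lambda=\beta R^{\beta}$. Let $\tau$ be given by Lemma~\ref{lem:bounded} for this $\Lambda$. That lemma and Claim~\ref{claim:marginal} give $Q_g\subseteq E_g$ such that, in the original weights,
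\[
\val(Q_g)\ge(1-\eps)^2\val(E_g),\qquad\cost(Q_g)\le2\val(Q_g)/\tau.
\]

Let $Q=\bigcup_gQ_g$. In any realization, we merge the solutions $\opt(Q_g)$ from the heaviest group to the lightest. Let $I$ be the feasible set built so far. Extend its $2k|I|$ vectors to a basis of the joint span of $I$ and $\opt(Q_g)$, using vectors of $\opt(Q_g)$. At most $2k|I|$ vectors of $\opt(Q_g)$ are left out. Drop the elements that own them, and add the others to $I$.

Charge at most $2k$ dropped elements of the group to each element that was already in $I$. An element that lies $t$ groups below $e$ has weight at most $w_eR^{-t}$. So $e$ is charged a total weight of at most $2kw_e/(R-1)\le\eps w_e$. Hence $\sum_g\val(Q_g)\le(1+\eps)\val(Q)$. It follows that $\val(Q)\ge(1-\eps)^4\val(E)$ and $\cost(Q)\le4\val(Q)/\tau$. Therefore $\Phi(\eps\tau/4)\ge(1-\eps)^5\val(E)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
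In each part we take $Q$ from Theorem~\ref{thm:main}. For every $F\subseteq E$ it satisfies
\begin{equation}\label{eq:sparse}
\tau\sum_{e\in Q\cap F}p_e\le\E|\opt(Q)\cap F|.
\end{equation}

(a) and (b). Use one survival variable for each vertex and each edge or arc, even if it is constant. The elements are the edges in (a) and the cycles in (b). Their literals state that all their vertices and edges survive, and they have no vectors. Feasibility is then vertex-disjointness, and $k$ is $3$ or $2h$.

Let $F$ be the set of elements through a vertex that survives with probability $a$. The right side of \eqref{eq:sparse} is at most $a$. Each $e\in F$ has $p_e\ge a\,p_Vp_E$ in (a) and $p_e\ge a\,p_V^{h-1}p_E^h$ in (b). This bounds $|Q\cap F|$. In (b) we query all arcs of the cycles in $Q$, and each cycle has two arcs at the vertex.

(c) Give each element one private variable. For an intersection, place the $k$ representations in independent subspaces. The right side of \eqref{eq:sparse} is at most $\rho(F)$.

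(d) The elements are the triples (bidder, valuation, bundle) of positive value. The only literal of a triple states that the bidder has this valuation. Its vectors are the unit vectors of the items in the bundle. Let $F$ be the set of triples with a fixed bidder and valuation. Then \eqref{eq:sparse} gives $|Q\cap F|\le1/\tau$.

For optimality, use unit weights and take a large star in (a), many $h$-cycles that share one vertex and are otherwise disjoint in (b), and a large matroid of rank one in (c). The optimal values tend to $p_V$, $p_V$ and $1$. With $d$ queries at the center, or $d$ queries in total in (c), the values are at most $dp_V^2p_E$, $dp_V^hp_E^h$ and $dp$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
We use the kind of matroid that appears in the oracle lower bound of Jensen and Korte~\cite{JK82}. The elements are disjoint pairs of points, partitioned into many groups of $s$ pairs. Declare a set of points independent if it has at most $2s$ points, unless it is a union of $s$ pairs that do not form a group. Two excluded sets of size $2s$ share at most $2s-2$ points, so this defines a sparse paving matroid.

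The feasible sets of pairs are the groups and the sets of at most $s-1$ pairs. Let each pair be realized independently with probability $p$. With enough groups, $\val(E)\ge s-1/4$, and so $(1-\frac1{4s})\val(E)\ge s-1/2$. A set $Q$ contains at most $|Q|/s$ whole groups, which gives $\val(Q)\le s-1+|Q|p^s/s$. Hence $|Q|\ge\frac s2p^{-s}$ is necessary.
\end{proof}

\begin{thebibliography}{BFHR19}\small

\bibitem[ABGR25]{ABGR25} A.~Azarmehr, S.~Behnezhad, A.~Ghafari, and R.~Rubinfeld. Stochastic matching via in-n-out local computation algorithms. \emph{STOC}, 2025.

\bibitem[ACR26]{ACR26} S.~Ahmadian, E.~Cohen, and M.~Roghani. Locally sparsified, globally near-optimal: Matching under independent vertex arrivals. arXiv:2609.27161, 2026.

\bibitem[AKL16]{AKL16} S.~Assadi, S.~Khanna, and Y.~Li. The stochastic matching problem with (very) few queries. \emph{EC}, 2016.

\bibitem[ALWZ21]{ALWZ21} R.~Alweiss, S.~Lovett, K.~Wu, and J.~Zhang. Improved bounds for the sunflower lemma. \emph{Annals of Mathematics}, 2021.

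\bibitem[BD20]{BD20} S.~Behnezhad and M.~Derakhshan. Stochastic weighted matching: $(1-\eps)$ approximation. \emph{FOCS}, 2020.

\bibitem[BDH$^+$15]{Blum15} A.~Blum, J.~Dickerson, N.~Haghtalab, A.~Procaccia, T.~Sandholm, and A.~Sharma. Ignorance is almost bliss: Near-optimal stochastic matching with few queries. \emph{EC}, 2015.

\bibitem[BDH20]{BDH20} S.~Behnezhad, M.~Derakhshan, and M.~Hajiaghayi. Stochastic matching with few queries: $(1-\eps)$ approximation. \emph{STOC}, 2020.

\bibitem[Beh26]{Beh26} S.~Behnezhad. Stochastic matching with polynomial degree. arXiv:2611.03367, 2026.

\bibitem[BFHR19]{BFHR19} S.~Behnezhad, A.~Farhadi, M.~Hajiaghayi, and N.~Reyhani. Stochastic matching with few queries: New algorithms and tools. \emph{SODA}, 2019.

\bibitem[DKP23]{DKP23} S.~Dughmi, Y.~H. Kalayci, and N.~Patel. On sparsification of stochastic packing problems. \emph{ICALP}, 2023.

\bibitem[DS25]{DS25} M.~Derakhshan and M.~Saneian. Query efficient weighted stochastic matching. \emph{ICALP}, 2025. arXiv:2311.08513.

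\bibitem[FGH22]{FGH22} A.~Farhadi, J.~Gilbert, and M.~Hajiaghayi. Generalized stochastic matching. \emph{AAAI}, 2022.

\bibitem[GP13]{GP13} M.~Gupta and R.~Peng. Fully dynamic $(1+\eps)$-approximate matchings. \emph{FOCS}, 2013.

\bibitem[JK82]{JK82} P.~M. Jensen and B.~Korte. Complexity of matroid property algorithms. \emph{SIAM Journal on Computing}, 1982.

\bibitem[KZ24]{KZ24} A.~Kupavskii and D.~Zakharov. Spread approximations for forbidden intersections problems. \emph{Advances in Mathematics}, 2024.

\bibitem[Lov77]{Lov77} L.~Lov\'asz. Flats in matroids and geometric graphs. In \emph{Combinatorial Surveys}, Academic Press, 1977.

\bibitem[Mar96]{Mar96} K.~Marton. A measure concentration inequality for contracting Markov chains. \emph{Geometric and Functional Analysis}, 1996.

\bibitem[Mar09]{Marx09} D.~Marx. A parameterized view on matroid optimization problems. \emph{Theoretical Computer Science}, 2009.

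\bibitem[Mon08]{Mon08} A.~Montanari. Estimating random variables from random sparse observations. \emph{European Transactions on Telecommunications}, 2008.

\bibitem[PP24]{PP24} J.~Park and H.~T. Pham. A proof of the Kahn--Kalai conjecture. \emph{Journal of the AMS}, 2024.

\bibitem[RT12]{RT12} P.~Raghavendra and N.~Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. \emph{SODA}, 2012.

\end{thebibliography}

\end{document}
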